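# THE MINIMAL NUMBER OF SINGULAR FIBERS OF A SEMISTABLE CURVE OVER $\mathbb P^1$ IN EVERY GENUS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper gives a complete answer to

**Szpiro's Question** ([Sz], [Be]). *What is the least number $\sigma(g)$ of singular fibers of a non-trivial semistable fibration $f:S\to\mathbb P^1_{\mathbb C}$ of genus $g$?*

The known general bounds leave two possibilities in each genus $g\ge2$.

**Theorem of Beauville and Tan** ([Be], [Ta]; see also [Ng]). *We have $\sigma(1)=4$, and $5\le\sigma(g)\le6$ for $g\ge2$.*

Five singular fibers occur in genus 2 [Ta], in genus 3 [Be], and in genus 6, for the Wiman–Edge pencil [DFL]. Tan, Tu and Zamora [TTZ] proved that five singular fibers force $S$ to be ruled. When $S$ is rational and the general fiber is not hyperelliptic, Castañeda and Zamora [CZ] obtained $g\le17$. Castañeda-Salazar, Mendes Lopes and Zamora [CMZ] improved this to $g\le11$ under the same hypotheses.

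Our main result is

**Theorem 1.**
$$\sigma(g)=\begin{cases}4,& g=1,\\ 5,& g=2,3,4,5,6,9,\\ 6,& g=7,8\ \text{ or }\ g\ge10.\end{cases}$$

It follows from the bounds above, the examples of Sect. 4, and the following classification. No hypothesis is made on $S$ or on the general fiber.

**Theorem 2.** *Up to isomorphism, there is exactly one semistable fibration over $\mathbb P^1$ of genus $g\ge7$ with five singular fibers. It has genus 9, and is the pencil of Sect. 4.1.*

As in [CMZ], the proof begins with adjunction and Tan's inequality. These lead to pencils of degree 2 or 3 on a ruled surface, or to bi-anticanonical pencils. We exclude degree 2 by the Milnor–Wood inequality. We exclude degree 3 by means of hypergeometric periods with exponent $1/6$, which appear in Kondō's work on genus 4 [Ko].

The remaining pencils are Teichmüller curves. Such curves were brought into this subject by Lu, Tan and Zuo [LTZ], using Möller's theorem [Mö]; for flat structures on the Wiman–Edge pencil see [FL]. We classify them by comparing their cylinder decompositions with horocycle packings of the five-punctured sphere.

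## 2. Preliminaries

In Sects. 2 and 3, $f$ is a relatively minimal semistable fibration of genus $g\ge7$ with five singular fibers. We denote the fibers by $F_t$, the set of critical values by $\Sigma$, and put $U=\mathbb P^1\setminus\Sigma$.

**2.1. Invariants and the adjoint model.** Let $K_f=K_S+2F$ and $\chi_f=\deg f_*\mathcal O(K_f)=\chi(\mathcal O_S)+g-1>0$. The total number of nodes in the fibers is $e_f=12\chi_f-K_f^2$. Lemma 3.1 of [Ta], and inequality (5) of [Ta] with $e=5$, give
$$K_f^2<6(g-1),\qquad K_f^2\le4(g-1)+\tfrac3{25}e_f.\tag1$$

**Lemma 2.1.** *One of the following holds.*

(A) *$f$ comes from a pencil of reduced nodal curves $F_t$ on a $\mathbb P^1$-bundle $Y\to C$, of degree $n\in\{2,3\}$ over $C$, and smooth for $t\in U$.*

(B) *$e_f=7g+5$, and $2K_f-3F$ is linearly equivalent to an effective divisor supported on disjoint sections and on components of singular fibers.*

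*Proof.* Put $L=K_S+F$. Riemann–Roch on $\mathbb P^1$ gives $h^0(L)\ge\chi_f>0$. A curve on which $L$ is negative would therefore be a $(-1)$-curve in a fiber. So $L$ is nef.

Contract successively the $(-1)$-curves $\Theta$ with $L\cdot\Theta=0$, that is, with $F\cdot\Theta=1$. Call the result $Y$; then $L$ is the pullback of $K_Y+F$. At each step, either $\Theta$ meets $F_t$ transversally in one point, or it is a component of $F_t$ meeting the rest in two points. Hence the members stay nodal, and the smooth ones stay smooth.

Suppose that $K_Y+L$ is not nef. By the cone theorem, either $Y$ is a $\mathbb P^1$-bundle on whose rulings $L$ has degree 0 or 1, or $Y=\mathbb P^2$ and $\deg F\le5$. The latter gives $g\le6$, so (A) holds.

Suppose that $K_Y+L$ is nef, and put $d=L^2=K_f^2-4(g-1)$. Then
$$0\le L\cdot(K_Y+L)=2(d-g+1).$$
By (1), $K_S\cdot L=d-2(g-1)<0$. Thus $S$ is ruled, $\chi_f\le g$, and $e_f\le8g+4-d$. Now (1) gives $7d\le6g+3$, whence $d=g-1$. By the Hodge index theorem, $K_Y+L$ is numerically trivial. So $-K_Y$ is nef and big, $Y$ is rational, and $K_Y+L\sim0$. It follows that $e_f=7g+5$, and that $2K_f-3F=K_S+L$ is equivalent to an effective exceptional divisor of $S\to Y$. By adjunction its components are vertical $(-2)$-curves and $(-1)$-sections. The sections are disjoint by negative definiteness. **Q.E.D.**

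**2.2. The Milnor–Wood inequality.** The next lemma is Morita's bound for sections of surface bundles [Mo], with singular fibers allowed.

**Lemma 2.2.** *Consider a family of stable pointed curves over a compact curve $T$, smooth over a Zariski open set $T^\circ$ with $\chi(T^\circ)<0$. On the minimal regular model, each marked section $\Theta$ satisfies $-\Theta^2\le-\chi(T^\circ)$.*

*Proof.* Let $T^\circ$ have genus $h$ and $s$ punctures. Replace the point $\Theta$ of a fiber by a boundary circle, and the other marked points by punctures. The monodromy expresses the $(-\Theta^2)$-th power of the boundary twist as a product of $h$ commutators and $s$ multitwists, along curves not parallel to the boundary.

The mapping class group acts on the line of geodesic rays issuing from a lift of the boundary to the universal cover. The boundary twist is central and acts as the unit translation. Each of our multitwists has a fixed point, so it moves every point by less than 1. A commutator moves every point by less than 2 (cf. [Wo]). Hence $-\Theta^2\le2h+s=2-\chi(T^\circ)$. Apply this to unramified covers of $T^\circ$ of large degree, and divide by the degree. **Q.E.D.**

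**2.3. Curvature of Hodge bundles.** Let $H^{1,0}\oplus H^{0,1}$ be a polarized complex variation of Hodge structure over a domain with coordinate $t$. Let $\omega$ be a holomorphic section of $H^{1,0}$, and let $\xi$ be the $(0,1)$-part of $\nabla_{\partial_t}\omega$. Griffiths' curvature formulas [Sc, §7] give
$$\partial_t\partial_{\bar t}\log\|\omega\|^2\ge-\frac{\|\xi\|^2}{\|\omega\|^2},\qquad \partial_t\partial_{\bar t}\log\|\xi\|^2\ge\frac{\|\xi\|^2}{\|\omega\|^2}.\tag2$$
Suppose both are identities. Then the lines $\mathbb C\omega$ and $\mathbb C\xi$ are parallel for the Chern connections, and the adjoint Higgs field maps the second to the first. Their sum is thus a flat subbundle.

We apply this to $H^1$ of a family of pointed curves, with unitary coefficients of rank one (cf. [DM, §2]). If the Beltrami differential $\nu$ represents $\partial_t$, then $\xi$ is the orthogonal projection of $\nu\omega$ to the antiholomorphic forms. So
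$$\|\xi\|^2\le\int|\nu|^2|\omega|^2.\tag3$$

**2.4. Horocycles.** We refer to [Pe] for the following facts. A nonzero vector $\pm v\in\mathbb R^2$ defines a horocycle in the hyperbolic plane, and $|v\wedge v'|$ is the *$\lambda$-length* between two horocycles. In an ideal triangle with $\lambda$-lengths $x,y,z$, the horocyclic arc opposite to $z$ has length $z/(xy)$.

A finite-area surface with a horocycle at each cusp has a *Delaunay* ideal triangulation. Its $\lambda$-lengths satisfy the triangle inequalities. Moreover, if $(x,y,z)$ and $(x',y',z)$ are the triangles on the two sides of an edge, then
$$\frac{x^2+y^2-z^2}{xy}+\frac{x'^2+y'^2-z^2}{x'y'}\ge0.\tag4$$

## 3. The proof of Theorem 2

**3.1. Pencils on ruled surfaces.** Assume (A), and let $\gamma$ be the genus of $C$. The discriminant $D(x,t)$ of $F_t\to C$ has degree $2n-2$ in $t$. It defines a divisor $B\subset C\times\mathbb P^1$. Since $F_t$ is reduced, each slice $B_t$ is a divisor on $C$, of degree
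$$N=2g-2-n(2\gamma-2).$$
The divisor $B_t$ moves with $t$, because $f$ is not isotrivial. In particular $N>0$.

**Lemma 3.1.** *The case $n=2$ is impossible.*

*Proof.* The divisor $B_t$ is reduced for $t\in U$. For $t\in\Sigma$ its multiplicities are at most 2, since $F_t$ is nodal. After a base change $T\to\mathbb P^1$ of degree $k$, unramified over $U$, the divisor $B$ splits into $N$ sections $x_i$ of $C\times T\to T$. They collide only in pairs, and only over $\Sigma$.

Blow up until they become disjoint sections $\Theta_i$. Since $x_i^2=-K_C\cdot x_i$, we get
$$-\sum\Theta_i^2=-\sum x_i^2+\sum_{i\ne j}x_i\cdot x_j=k(B^2+2K_C\cdot B)=k(4N+8\gamma-8).$$
By Lemma 2.2 this is at most $3kN$. Hence $N\le8-8\gamma$, which forces $\gamma=0$ and $g\le3$. **Q.E.D.**

**Lemma 3.2.** *The case $n=3$ is impossible.*

*Proof.* Choose $t$ so that $\infty$ is a general point. We can write
$$2\gamma-2+N/6=(g-1)/3+\gamma-1=\sum a_j,\qquad\tfrac12\le a_j<1,$$
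because this number is at least 1. Choose general points $x_j\in C$. There is a multivalued 1-form $\omega_0$ on $C$ with unitary monodromy and divisor $\sum a_jx_j-B_0/6$. Put
$$\omega_t=\omega_0\,\bigl(D(x,0)/D(x,t)\bigr)^{1/6}.$$
Apply Sect. 2.3 to $C$, marked by the $x_j$ and the points of $B_t$, away from the finitely many times at which marked points collide.

Let $t_0$ be a collision time, and put $s=t-t_0$. Consider a cluster of points merging at $t_0$. Let $\delta$ be its diameter, and let $-w$ be the total order of $\omega_t$ on it. Since $F_{t_0}$ is nodal, the possibilities are these:

| | origin of the cluster | $w$ | $\delta$ |
|---|---|---|---|
| (a) | a smooth point of total ramification | $1/3$ | $O(\lvert s\rvert^{3/2})$ |
| (b) | a node, both branches transverse to the ruling | $1/3$ | $O(\lvert s\rvert^{1/2})$ |
| (c) | a node, one branch tangent to the ruling | $1/2$ | $O(\lvert s\rvert^{2/3})$ |
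| (d) | a ruling contained in $F_{t_0}$ | $2/3$ | $O(\lvert s\rvert)$ |
| (e) | a point of $B_t$ crossing $x_j$ | $\frac16-a_j$ or $\frac13-a_j$ | $O(\lvert s\rvert)$ |

To check (a) and (c), write the curve locally as $y^3+ay+b=0$, so that $D=4a^3+27b^2$. In (a), $(b,s)$ are coordinates on $C\times\mathbb P^1$, and $a=O(|b|+|s|)$. In (c), $(a,s)$ are coordinates, and $b=O(|a|^2+|s|)$. In (b), $\delta^2$ is the modulus of the discriminant of a quadratic polynomial depending holomorphically on $s$. In (d), all coefficients of the binary cubic vanish, so $B$ has multiplicity at least 4, while $B_{t_0}$ has multiplicity exactly 4. In (e), the moving point has multiplicity 1 or 2 in $B_t$. These observations give the table.

As $w<1$ in all cases, $\|\omega\|$ is locally bounded. To estimate $\xi$, note that the points $b_k(s)$ of a cluster are Puiseux series. Thus
$$|b_k'-b_l'|=O(|b_k-b_l|/|s|).$$
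The same holds with $b_l$ replaced by the barycenter, which is holomorphic in $s$. The velocities relative to the barycenter therefore extend to a vector field with Lipschitz constant $O(1/|s|)$, supported in a disc of radius $2\delta$. The velocities of the barycenters and of the remaining points extend to a field with bounded derivatives.

The $\bar\partial$-derivative of the total field represents $\partial_t$. The integral of $|\omega|^2$ over the disc is $O(\delta^{2-2w})$, by Hölder's inequality in (a)–(d) and directly in (e). So (3) gives
$$\|\xi\|^2=O\Bigl(1+\sum|s|^{-2}\delta^{2-2w}\Bigr).$$
Cases (b)–(d) occur only over $\Sigma$. Hence $\|\xi\|$ is bounded near $t_0\notin\Sigma$, and is $O(|s|^{-2/3})$ near $t_0\in\Sigma$. At infinity, $\|\omega\|=O(|t|^{-2/3})$ and $\|\xi\|=O(|t|^{-8/3})$, since $D$ has degree 4 in $t$.

If $\xi\equiv0$, then $\log\|\omega\|$ is subharmonic on $\mathbb C$ and tends to $-\infty$, which is absurd. So $\xi\not\equiv0$. By (2), the logarithm of
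$$\|\omega\|\,\|\xi\|\prod_{t_i\in\Sigma}|t-t_i|^{2/3}$$
is subharmonic, and by our estimates it is bounded above. It is therefore constant. Thus $\omega$ and $\xi$ span a flat plane. The periods of $\omega$ then span a 2-dimensional space, and the Wronskian of any basis has modulus $c\prod|t-t_i|^{-2/3}$ with $c>0$.

Now take a collision of type (e), at a time $t_0\notin\Sigma$. The period $u$ along the vanishing segment is $s^{1-w}$ times a unit, with $w<0$. Let $v$ be an independent period along an arc joining marked points. It is bounded on sectors at $t_0$, so $v'=O(1/|s|)$ on smaller sectors. Then $uv'-u'v=O(|s|^{-w})$ tends to 0, a contradiction. **Q.E.D.**

**3.2. The flat surface.** From now on (B) holds. Since $\Omega^1_{\mathbb P^1}(\log\Sigma)$ has degree 3, we obtain a section $q$ of $\mathcal O(2K_f)\otimes f^*T_{\mathbb P^1}(-\log\Sigma)$. Let $X$ be a smooth fiber, with the flat metric of the quadratic differential $q|_X$.

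**Lemma 3.3.** *The group $\Gamma=\pi_1(U)$ acts on $X$ by affine maps, and the derivative identifies it with a Fuchsian group uniformizing $U$.*

*Let $a$ be the direction fixed by a primitive parabolic $P_a\in\Gamma$. The saddle connections in direction $a$ form a graph $G_a$ which cuts $X$ into cylinders $\alpha$. The map $P_a$ fixes $G_a$ pointwise and twists $\alpha$ exactly $n_\alpha\ge1$ times, where $\sum n_\alpha$ is the number of nodes of the corresponding fiber.*

*All zeros of $q|_X$ are simple.*

*Proof.* The first assertion says that $U$ is a Teichmüller curve generated by $q$. This is a case of the characterization in [Mö] and [HLZ, Theorem B]; here is a short proof.

Uniformize $U$ by the half-plane $\operatorname{Im}\zeta>0$, and write $q=q_\zeta\otimes\partial_\zeta$. The function $\log(\int|q_\zeta|/\operatorname{Im}\zeta)$ descends to $U$. It is bounded above, because the area of a section of $2K_f$ grows at most logarithmically near a nodal fiber.

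By (B), the zeros of $q_\zeta$ never collide. So $\omega=\sqrt{q_\zeta}$ is a 1-form on a smooth family of double covers. The extremal Beltrami differential $\nu$ representing $\partial_\zeta$ satisfies $\|\nu\|_\infty\le1/(2\operatorname{Im}\zeta)$ by Royden's theorem [Ro]. We may use its pullback to compute $\xi$, since the product of $\omega$ with an anti-invariant holomorphic 1-form descends to a holomorphic quadratic differential.

By (2) and (3), our function is subharmonic, hence constant. Equality forces $|\nu|=1/(2\operatorname{Im}\zeta)$ and makes $\nu\omega$ antiholomorphic. So $\nu$ is a constant multiple of $\bar q/|q|$. An infinitesimally isometric holomorphic disc in Teichmüller space is a Teichmüller disc [EKK]. This proves the first assertion.

A parabolic direction decomposes $X$ into cylinders, and a power of $P_a$ is a multitwist along their cores [Ve]. But $P_a$ itself is isotopic to the product of the twists along the vanishing cycles. Hence the cores are the vanishing cycles, up to isotopy. The finite-order automorphism which $P_a$ induces on the ribbon graph $G_a$ is then isotopically trivial, so it is the identity. This gives the second assertion.

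The rays at a zero of order $k$ form a $(k+2)$-fold cover of $\mathbb{RP}^1$. The five standard generators of $\Gamma$ act on this circle with fixed points. On the universal cover of $\mathbb{RP}^1$, the product of their lifts with fixed points is the $\pm3$rd power of the deck generator, since $\chi(U)=-3$. Thus $k+2$ divides 3, and $k=1$. **Q.E.D.**

**3.3. Inequalities for cylinders.** Choose the sign of $\wedge$ so that the derivative of each positively oriented $P_a$ is $v\mapsto v+(p_a\wedge v)p_a$, for some $p_a\in\mathbb R^2$. Put
$$E=6(g-1),\qquad r_a=\sum_\alpha\frac1{n_\alpha},\qquad u_a=\frac{r_a}E,$$
$$\rho(a,b)=|p_a\wedge p_b|,\qquad\lambda(a,b)=\rho(a,b)\sqrt{u_au_b}.$$
The numbers $r_a,u_a$ depend only on the puncture of $U$. Summing over the five punctures,
$$\sum u_i\le\frac{7g+5}{6g-6}\le\frac32.\tag5$$
The horocycle of $\sqrt{u_a}\,p_a$ has length $1/u_a$ in $U$, and $\lambda$ is the $\lambda$-length for these horocycles.

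At each zero, $G_a$ has three *corners* of angle $\pi$. Let $k_\alpha,k'_\alpha$ be the numbers of corners on the two boundary circles of $\alpha$. Then $\sum(k_\alpha+k_\alpha')=2E$.

For another cusp direction $b$, let $d_\alpha(b)$ be the number of segments of $G_b$ crossing $\alpha$. One segment issues from each corner, so $d_\alpha(b)\ge\max(k_\alpha,k'_\alpha)$. Counting the ends of segments gives
$$\sum_\alpha d_\alpha(b)=E+x(a,b),$$
where $x(a,b)$ is the number of crossings of $G_a$ and $G_b$ away from the zeros.

Let $c_\alpha p_a$ be the vector of the core of $\alpha$, with $c_\alpha>0$. The height of $\alpha$, measured by $p_a\wedge\cdot\,$, is $h_\alpha=n_\alpha c_\alpha$. Let $N_{\alpha\beta}$ be the intersection numbers of the cores in directions $a$ and $b$. Then $d_\alpha(b)=\sum_\beta N_{\alpha\beta}$. As in Thurston's construction [Th],
$$\rho\,c_\alpha=\sum_\beta N_{\alpha\beta}n_\beta c_\beta,\qquad\rho\,c_\beta=\sum_\alpha N_{\alpha\beta}n_\alpha c_\alpha,\qquad\rho=\rho(a,b).\tag6$$
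By Perron–Frobenius, the matrix $(\sqrt{n_\alpha}N_{\alpha\beta}\sqrt{n_\beta})$ has norm $\rho$. Apply it to the vector $(n_\beta^{-1/2})$, and then use Cauchy–Schwarz:
$$\sum_\alpha n_\alpha d_\alpha(b)^2\le\rho^2r_b,\qquad E+x(a,b)\le\rho\sqrt{r_ar_b}.\tag7$$
In particular $\lambda(a,b)\ge1$.

We call $X$ *full* if there are a lattice $\Lambda$ and flat charts, with transitions $z\mapsto\pm z+\ell$ for $\ell\in\Lambda$, in which the lattice points are exactly the zeros. Suppose $\lambda(a,b)=1$. Equality in (7) gives $x(a,b)=0$, and shows that the heights are constant in each of the two directions. So $G_a\cup G_b$ tiles $X$ by equal parallelograms whose vertices are the zeros. Thus
$$\lambda(a,b)=1\ \Longrightarrow\ X\text{ is full}.\tag8$$

**Lemma 3.4.** *For distinct cusp directions $a,b,c$, put*
$$\tau=\frac{\rho(b,c)}{\rho(a,b)\rho(a,c)},\qquad\eta=\frac\tau{u_a}=\frac{\lambda(b,c)}{\lambda(a,b)\lambda(a,c)},\qquad m=\frac{\lambda(a,b)+\lambda(a,c)}2.$$

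1) *If $\tau$ is irrational, then $2m\ge2+u_a$.*

2) *If $\tau\ge1/6$, then $m^2\eta^2\ge3\eta-2$.*

*Proof.* Call an $a$-cylinder $\alpha$ *clean* if all its $b$-segments and $c$-segments have both ends at corners. In that case $d_\alpha(b)=d_\alpha(c)=k_\alpha=k'_\alpha$. Otherwise
$$d_\alpha(b)+d_\alpha(c)\ge k_\alpha+k'_\alpha+1.$$
Crossing $\alpha$ in direction $b$ and returning in direction $c$ rotates a boundary circle by $\tau n_\alpha$ turns. If $\alpha$ is clean, this rotation preserves the corners, so $\tau n_\alpha k_\alpha$ is an integer.

If $\tau$ is irrational, no cylinder is clean. There are at least $r_a$ cylinders, so 1) follows from (7).

For 2), put
$$\phi_\alpha=\tau n_\alpha(k_\alpha+k'_\alpha)/2,\qquad\psi_\alpha=\tau n_\alpha(d_\alpha(b)+d_\alpha(c))/2.$$
We claim that $\psi_\alpha^2\ge3\phi_\alpha-2$. For clean $\alpha$ this holds because $\psi_\alpha=\phi_\alpha$ is an integer. Otherwise $\psi_\alpha\ge\phi_\alpha+1/12$, and
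$$(\phi+\tfrac1{12})^2-3\phi+2=(\phi-\tfrac{17}{12})^2.$$
Now average with the weights $1/(n_\alpha r_a)$. The mean of $\phi$ is $\eta$. By (7) and the triangle inequality, the mean of $\psi^2$ is at most $m^2\eta^2$. **Q.E.D.**

**3.4. Arithmeticity.**

**Lemma 3.5.** *The group $\Gamma$ preserves a lattice in $\mathbb R^2$.*

*Proof.* Suppose that $\rho(a,b)^2$ is rational for some $a\ne b$. By (6), $(c_\alpha)$ is the Perron vector of an irreducible integer matrix with rational eigenvalue. So the $h_\alpha$ are commensurable, and likewise the $h_\beta$. The parallelograms cut out by $G_a\cup G_b$ have sides $h_\beta p_a/\rho$ and $h_\alpha p_b/\rho$. The vectors of the saddle connections therefore generate a lattice, and it is $\Gamma$-invariant.

Assume, then, that every $\rho(a,b)^2$ is irrational. In an ideal triangle, the product of the numbers $\tau$ at two vertices $a,b$ is $\rho(a,b)^{-2}$. So at least two of its three $\tau$'s are irrational.

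Take a Delaunay triangulation for $\lambda$. It has six triangles. For a triangle with sides $1\le x\le y\le z$, let
$$A=\frac{x^2+y^2+z^2}{xyz},\qquad m=\frac{x+y}2,\qquad\eta=\frac z{xy}.$$
Here $A$ is the total length of its horocyclic arcs. By convexity in $z\in[y,x+y]$,
$$A\le\frac2x+\frac2y-\frac2{x+y}\le2+\frac2{2m-1}-\frac1m\le3.\tag9$$
Let $\bar A$ be the mean of $A$ over the six triangles, and let $\mu=\min u_i\le0.3$. By (5),
$$6\bar A=\sum\frac1{u_i}\ge\frac1\mu+\frac{16}{3/2-\mu}.$$
The right side is at least $50/3$. It also lies above its tangent line $18.24-5.76\mu$ at $\mu=1/4$. Together with $\bar A\le3$, this gives
$$\mu\ge\tfrac16,\qquad\bar A\ge\tfrac{25}9,\qquad\bar A>3-\tfrac56\mu.\tag{10}$$

Call a triangle *large* if $A\ge\bar A$. We claim that a large triangle satisfies
$$x+y<2.2,\qquad\sqrt3<z<2.2.\tag{11}$$
By (9) and (10), $m<1.1$. It remains to prove $z>\sqrt3$.

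Lemma 3.4, 1) applies at two vertices, so $2+\mu\le x+z\le m+\eta m^2$. Also $A=\eta+(x^{-2}+y^{-2})/\eta$. Hence (10) gives
$$\Phi(\eta,m):=\eta+\frac{1+(2m-1)^{-2}}\eta\ge\frac{25}9,$$
$$\Psi(\eta,m):=\Phi(\eta,m)+\frac56(m+\eta m^2-2)>3.$$
Both functions are convex in each variable, and $\Phi$ decreases in $m$. We have $\eta\ge1/m$. If $\eta\ge1$, then $\tau\ge\mu\ge1/6$ at the vertex opposite to $z$, so $m^2\ge(3\eta-2)/\eta^2$. We exclude three ranges of $\eta$.

* Let $\eta\le12/11$. The functions $\Psi(1/m,m)$ and $\Psi(12/11,m)$ are convex in $m$. They equal 3 at $m=1$, and are less than $2.94$ and $2.995$ at $m=1.1$. So $\Psi\le3$, which is impossible.
* Let $12/11\le\eta\le9/8$. Then $m\ge1.03$, and $m\le1.07$ because $\Phi(\eta,1.07)<2.72$. We have $\Psi(9/8,1.03)<2.992$ and $\Psi(9/8,1.07)<2.997$. With the previous case, convexity again gives $\Psi\le3$.
* Let $9/8\le\eta\le8/5$. Then $m\ge1.04$. Evaluation at the two endpoints gives $\Phi<2.776<25/9$, which is impossible.

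So $\eta>8/5$. If $\eta\le2$, then $z\ge\eta(2m-1)\ge2\sqrt{3\eta-2}-\eta>\sqrt3$. If $\eta>2$, then $z\ge\eta>\sqrt3$. This proves (11).

Attach each large triangle to its neighbor $(x',y',z)$ across the side $z$. From (11) we get $(z^2-x^2-y^2)/(xy)>0.46$. So (4) gives $x'^2+y'^2>3.46$, and hence $x'+y'>2.5$. By (9), the neighbor has $A'<2.54$, and it is not large. There are three cases.

* If one large triangle is attached to it, the two have total less than $5.54<2\bar A$.
* If two are attached, its sides lie in $(\sqrt3,2.2)^2\times[1,4.4]$. The function $A$ is strictly convex in each side, and its largest value at a vertex of this box is $7/3$. So the three triangles have total less than $25/3\le3\bar A$.
* If three are attached, then $A'\le\sqrt3$ by (9). The four have total at most $9+\sqrt3<4\bar A$.

Every remaining triangle has $A<\bar A$. Thus the six triangles have total less than $6\bar A$, a contradiction. **Q.E.D.**

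**3.5. The five critical values.** Let $\Lambda$ be any $\Gamma$-invariant lattice. Since $U$ has area $6\pi$, the group $\Gamma$ has index 18 in $\mathrm{PSL}(\Lambda)$. The Farey tessellation descends to a triangulation of the sphere with five vertices, possibly with loops and multiple edges. The degree $w_a$ of a vertex is its cusp width. For primitive vectors $v_a,v_b\in\Lambda$,
$$\rho(a,b)^2=w_aw_b\det\nolimits_\Lambda(v_a,v_b)^2.$$

**Lemma 3.6.** *The triangulation is the triangular bipyramid, with degrees $(3,3,4,4,4)$, or it has degrees $(6,6,2,2,2)$ or $(12,3,1,1,1)$. For a suitable choice of $\Lambda$ it is the bipyramid.*

*Proof.* We first show that $\rho^2\ge10$ for every simple arc joining two different punctures. Suppose that $\rho^2\le9$. Choose standard generators $P_1,\dots,P_5$ such that $P_4,P_5$ fix the ends of a lift of the arc. Then
$$|\operatorname{tr}P_1P_2P_3|=|2-\rho^2|\le7.$$
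Since $\lambda\ge1$, we have $u_4+u_5\ge2/3$. So $u_1+u_2+u_3\le5/6$.

Put $x=p_1\wedge p_2$, $y=p_2\wedge p_3$, $z=p_3\wedge p_1$, and let $M=xyz$ and $Q=x^2+y^2+z^2$. Then $\operatorname{tr}P_1P_2P_3=2-Q+M$. Minimize the integer $Q$ under cyclic permutations and Hurwitz moves of $(P_1,P_2,P_3)$. From $\lambda\ge1$ we get
$$|M|\ge\frac1{u_1u_2u_3}>46,\qquad J:=x^{-2}+y^{-2}+z^{-2}\le\frac{(u_1+u_2+u_3)^2}3\le\frac{25}{108}.$$
The trace bound now gives $M>0$ and $Q\ge M-5$. A Hurwitz move replaces $y$ by $y-xz$, so minimality gives $x^2,y^2,z^2\le M/2$. Therefore
$$0\le\frac{(M/2-x^2)(M/2-y^2)(M/2-z^2)}{M^2}=\frac M8-\frac Q4+\frac{MJ}2-1\le\frac14-\frac M{108}<0.$$
This contradiction proves the claim. In particular, distinct adjacent vertices satisfy $ww'\ge10$.

*Suppose there is a vertex of degree 1.* Its neighbor $a$ has degree at least 10. The other four degrees have sum at most 8, so no two of these four vertices are adjacent. None of them carries a loop, as one sees by looking at the side of the loop not containing $a$. Hence the loops at $a$ cut the sphere into four polygons, each containing one vertex, and some empty triangles. The dual graph is a tree whose leaves are monogons.

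Two adjacent polygons give a simple arc of determinant 2, so $4ww'\ge10$. Two monogons adjacent to one empty triangle would give a simple arc with $\rho^2=9$. The neighbor of an end of a longest path in the tree is therefore a polygon with $w\ge3$. Each branch at this polygon contains a leaf, and there are only three other polygons. So it is a triangle surrounded by three monogons, and the degrees are $(12,3,1,1,1)$.

*Suppose there is no vertex of degree 1.* A loop would have two vertices on each side, and these would be adjacent, of degrees 2 and 3. So there are no loops. If there are no multiple edges, we have the bipyramid.

Otherwise some digon contains a single vertex, of degree 2. Collapse this digon to an edge. We get a loopless triangulation with four vertices, of degrees $(3,3,3,3)$ or $(4,4,2,2)$. To avoid an edge with $ww'\le9$, the digon must lie on an edge joining the two vertices of degree 4. This gives $(6,6,2,2,2)$.

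Each of the three triangulations has a rotation of order 3. So in every case $U\cong\mathbb P^1\setminus\{0,\infty,\ t^3=1\}$. Hence $\Gamma$ is conjugate to the subgroup of $\mathrm{PSL}_2(\mathbb Z)$ defined by the bipyramid. **Q.E.D.**

**3.6. The surface is full.**

**Lemma 3.7.** *$X$ is full.*

*Proof.* By (8) we may assume that $\lambda(a,b)>1$ for all $a\ne b$. Let $p,p'$ be the poles of the bipyramid, with $r_p\le r_{p'}$. Let $e,e'$ be any two of its three equatorial vertices. Then
$$12r_pr_e>E^2,\qquad16r_er_{e'}>E^2,\qquad(\sqrt{r_e}+\sqrt{r_{e'}})^2\ge3(E-2r_p).\tag{12}$$
The last inequality is Lemma 3.4, 2) at $p$, where $\tau=1/3$.

Write $r_p=E/3-y$, and let $R$ be the sum of the three $r_e$. By (12),
$$R>3E/4,\qquad R\ge3E/4+9y/2.$$
Let $\kappa=\sum(n_\alpha-1/n_\alpha)$, summed over the cylinders at all five punctures, and put
$$\varepsilon=\sum r_i-\frac{17E}{12}=\frac{27-3g}2-\kappa.$$
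Since $\varepsilon\ge-2y+R-3E/4$, we get $\varepsilon>0$ and $-\varepsilon/2<y\le2\varepsilon/5$. The only values of $\kappa$ below 3 are $0$, $3/2$ and $8/3$. So $g$ is 7 or 8, and at most one $r_i$ is not an integer.

If $g=8$, then $\kappa=0$, $\varepsilon=3/2$ and $y=0$. By (12), $(r_i)=(14,14,11,11,11)$.

Let $g=7$. Then $r_er_{e'}>81$. Two of the $r_e$ are integers, with sum $s\ge19$, and the third exceeds $81/\lfloor s/2\rfloor$. So $R>28$, and
$$(1-\varepsilon)/2<y\le2\varepsilon/5.$$
This excludes $\varepsilon=1/3$. It leaves $y=0$, and $(\varepsilon,y)=(3/2,1/2)$ or $(3,1)$.

* For $(3/2,1/2)$ we have $r_{p'}\ge12$. So $\varepsilon\ge-1/2+9/4$, which is false.
* For $(3,1)$, the last inequality of (12) and integrality give $r_e+r_{e'}\ge22$. So $\sum r_i\ge55$, whereas $e_f=54$.
* For $y=0$, each $r_e>9$, so $R>29$. Hence $\kappa=0$ and $(r_i)=(12,12,10,10,10)$.

In both surviving cases all $n_\alpha=1$ and $r_p=E/3$. Fix a direction $p$ and three consecutive Farey neighbors $e_1,e_2,e_3$. Since $\sqrt{1440}<38$ and $\sqrt{1848}<43$, (7) gives $x(p,e_j)\le1$.

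The flows across a $p$-cylinder in these three directions differ by thirds of a turn. They divide its boundary points into *blocks*. A block consists of three points on each boundary circle, joined by nine segments. Suppose it has $k$ corners on one circle and $k'$ on the other. Then exactly $3(k+k')-2kk'$ of its segments have just one end at a corner.

The other end of such a segment is a crossing of $G_p$ with some $G_{e_j}$. So there are at most six such segments in all. A block with $0<k+k'<6$ has at least three of them, with equality only for $k+k'=1$ or $5$. The total number of corners is $2E$, a multiple of 6. So if there is such a block, there are exactly two, one with five corners and one with a single corner.

In that case, the three segments of the first block end at one point $o\in X$, which must be the unique crossing for every $j$. The three segments of the second block must then all reach $o$ from the other side of $G_p$. But they end at three different points of a boundary circle, a contradiction.

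Thus the corners fill exactly $E/3$ blocks, one in each of the $E/3$ cylinders. The segments in directions $e_1,e_2$ cut each cylinder into triangles whose vertices are the zeros. These triangles have parallel sides and are glued edge to edge. So they are all congruent, and $X$ is full. **Q.E.D.**

**3.7. Proof of Theorem 2.** Let $\Lambda$ be the lattice for which $X$ is full. It is generated by the vectors of the saddle connections, so it is $\Gamma$-invariant. In lattice units, each cylinder in direction $a$ has height 1 and circumference $w_a/n_\alpha$. These circumferences add up to $E$, so $u_a=1/w_a$. By (5) and Lemma 3.6, the triangulation belonging to $\Lambda$ is the bipyramid.

The directions of one face $(p,e,e')$ cut $X$ into $12(g-1)$ triangles. Let $\mathsf a,\mathsf b,\mathsf c$ be the involutions of this set of triangles given by crossing the side in direction $p,e,e'$. They generate a transitive group.

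The circumferences in directions $p,e,e'$ divide $3,4,4$. Those in direction $p'$, the other diagonal of the parallelogram with sides $e,e'$, divide 3. Nine triangles meet at each zero. Hence
$$(\mathsf{bc})^3=(\mathsf{ab})^4=(\mathsf{ac})^4=(\mathsf{abac})^3=1,\qquad(\mathsf{abc})^3=1.$$
The first four relations say that $\mathsf b,\mathsf c,\mathsf{aba},\mathsf{aca}$ satisfy the Coxeter relations of type $\tilde A_3$, with $\mathsf a$ acting as the half-turn of the diagram. The group which they define is $\mathbb Z^3\rtimes W(D_3)$, where
$$\mathsf a(x,y,z)=(1-x,y,-z),\quad\mathsf b(x,y,z)=(y,x,z),\quad\mathsf c(x,y,z)=(x,z,y).$$
In this group $(\mathsf{abc})^3$ is the translation by $(1,1,-1)$. Its conjugates generate a sublattice of index 4 in $\mathbb Z^3$. So the five relations define a group of order $4\cdot24=96$.

It follows that $12(g-1)$ divides 96. As $g\ge7$, we have $g=9$, and the action on the triangles is the regular one. This determines $X$ up to an affine map, and hence its Teichmüller disc.

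The group $\Gamma$ is determined by the face $(p,e,e')$, since the rotations of the bipyramid are transitive on faces. Its action on $X$ is determined, because each $P_a$ has a given derivative and fixes $G_a$ pointwise. So the family over $U$ is unique, and so is its relatively minimal model. Existence is shown in Sect. 4.1. **Q.E.D.**

## 4. Examples of genus 9, 4 and 5 with five singular fibers

Each pencil below has transverse base points and reduced nodal members, exactly five of which are singular. Blowing up the base points gives the required fibration. The curves have large automorphism groups, and no novelty is claimed for the curves themselves.

**4.1. Genus 9.** The map $x^2+x^{-2}$ has degree 4. Its critical points are simple, and its critical values are $2,-2,\infty$. Compose it with a Möbius transformation to get a map $\varphi$ whose critical values are the cube roots of unity. Consider the pencil
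$$\varphi(x)=t\,\varphi(y)$$
of bidegree $(4,4)$ on $\mathbb P^1\times\mathbb P^1$. It has 32 distinct base points. The members $t=0,\infty$ consist of four lines from each ruling. Any other member is singular exactly where both $x$ and $y$ are critical points of $\varphi$. Such points are nodes, and they occur exactly when $t^3=1$.

**4.2. Genus 4.** On the cubic surface $a^3+b^3+c^3+d^3=0$, consider the pencil $ab=t\,cd$. It has 12 distinct base points. The members $t=0,\infty$ consist of two smooth plane cubics meeting transversally in three points.

At a singular point of any other member,
$$(a^2,b^2,c^2,d^2)=\ell\,(b,a,-td,-tc),\qquad\ell\ne0.$$
No coordinate can vanish. So $ab=\ell^2$ and $cd=\ell^2t^2$, which gives $t^3=1$. For these $t$, parametrize the quadric by $(txy,1,x,y)$. The member becomes $(x^3+1)(y^3+1)=0$, a nodal union of six lines.

**4.3. Genus 5.** Let $\ell_1,\dots,\ell_5$ be linear forms on $\mathbb P^2$ defining the sides of a regular pentagon. The equations $y_i^2=\ell_i$ define a smooth surface in $\mathbb P^4$, which is a $(\mathbb Z/2)^4$-cover of $\mathbb P^2$. Pull back the pencil of lines through the center of the pentagon. We get 16 distinct base points.

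A line avoiding the ten points $\ell_i=\ell_j=0$ lifts to a smooth curve of genus 5. Over one of these ten points, the lift of a line has local equation $y_i^2=c\,y_j^2$ with $c\ne0$, which is a node. The ten points lie in pairs on the five axes of symmetry. So exactly five members are singular.

With the known examples of genus 2, 3 and 6, these give $\sigma(g)=5$ for $g=2,3,4,5,6,9$. For every other $g\ge2$, Theorem 2 and the theorem of Beauville and Tan give $\sigma(g)=6$. This proves Theorem 1.
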